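\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}
\numberwithin{equation}{section}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{theorem}[proposition]{Theorem}
\theoremstyle{definition}
\newtheorem{remark}[proposition]{Remark}
\newtheorem{definition}[proposition]{Definition}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\MA}{MA}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\Fut}{Fut}
\DeclareMathOperator{\DF}{DF}
\def\R{\mathbb R}\def\C{\mathbb C}\def\Q{\mathbb Q}\def\P{\mathbb P}
\def\cE{\mathcal E}\def\cM{\mathcal M}\def\cO{\mathcal O}\def\cA{\mathcal A}
\def\cX{\mathcal X}\def\cY{\mathcal Y}\def\cZ{\mathcal Z}\def\cT{\mathcal T}
\def\fk{\mathfrak k}\def\ft{\mathfrak t}\def\fg{\mathfrak g}
\def\om{\omega}\def\ep{\varepsilon}

\title[Wall-crossing near smooth and singular degenerations]{Local wall-crossing for canonical K\"ahler metrics near smooth and singular degenerations}
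\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the Yau--Tian--Donaldson correspondence, for constant scalar curvature and for extremal metrics, on a full neighbourhood of any cscK manifold, with the complex structure and the K\"ahler class both varying. No cohomological hypothesis is made, and existence is decided by finitely many polynomial walls. The method also applies to singular K\"ahler--Einstein central fibres, and to classes that do not extend to them. As a result, the correspondence for cscK metrics holds on every Fano manifold in a neighbourhood of the anticanonical class whose size depends only on the dimension.
\end{abstract}

\maketitle

\section{Introduction}

A basic problem in K\"ahler geometry is to decide which K\"ahler classes contain a constant scalar curvature (cscK) metric or, more generally, an extremal metric. The Yau--Tian--Donaldson conjecture proposes $K$-polystability, respectively relative $K$-polystability, as the answer. Versions with a strengthened stability condition are now theorems (\cite{BJ,DZ,Tru1,Tru2}), while a counterexample to the original statement is given in \cite{Liu}. One would therefore like to know where the original statement does hold, and where it can be checked in finite terms.

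Perturbation theory gives such information near a cscK manifold $(X_0,\om_0)$. LeBrun and Simanca varied the K\"ahler class (\cite{LS}), and Sz\'ekelyhidi and Ortu varied the complex structure (\cite{Sz,Ortu}). Sektnan and Tipler varied both (\cite[Theorem 1.1]{ST}). They assume
$$h^{0,1}(X_0)=h^{0,2}(X_0)=0,\qquad H^2(X_0,TX_0)=0,$$
and fix a small polarised deformation $X$ and a class $\alpha\in H^{1,1}(X,\R)$. They then find $\ep_0>0$, depending on $X$ and $\alpha$, such that for $|\ep|<\ep_0$ the $K$-polystability of $(X,[\om_0]+\ep\alpha)$ yields a cscK metric and is governed by Futaki invariants of $X_0$.

Our first result removes the three hypotheses, is uniform in $X$ and $\alpha$, and covers extremal metrics. Let $(X_b)_{b\in B}$ be the Kuranishi family of $X_0$. The base $B\subset V=H^1(X_0,TX_0)$ may be singular. The reduced automorphism group $G=\Aut_r(X_0)$ is reductive and acts on $V$. To each $\kappa\in H^2(X_0,\R)$ near $[\om_0]$ we attach a homomorphism $F_\kappa:G\to\R$, which is the Futaki character of $(X_0,\kappa)$ when $\kappa$ has type $(1,1)$ on $X_0$. For such a homomorphism $F$ and a one-parameter subgroup $\lambda$, write $F(\lambda)=F(\lambda(e^{-1}))$. Following King \cite{King}, we call $b\in V$ \emph{$F$-polystable} if $F(\lambda)\ge0$ whenever $\lim_{\tau\to0}\lambda(\tau)b$ exists, with equality only if the limit lies in $Gb$.

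\begin{theorem}\label{thm:main}
Let $(X_0,\om_0)$ be any compact cscK manifold. There is a neighbourhood of $(0,[\om_0])$ in $B\times H^2(X_0,\R)$ such that the following hold for all $(b,\kappa)$ in it with $\kappa\in H^{1,1}(X_b)$.
\begin{enumerate}[(i)]
\item $X_b$ has a cscK metric in $\kappa$ if and only if $(X_b,\kappa)$ is $K$-polystable, if and only if $b$ is $F_\kappa$-polystable.
\item $X_b$ has an extremal metric in $\kappa$ if and only if $(X_b,\kappa)$ is relatively $K$-polystable.
\item For fixed $b$, the conditions in (i) and (ii) depend only on the signs at $\kappa$ of finitely many polynomials, which do not depend on $b$.
\end{enumerate}
In (i) and (ii), test configurations with smooth central fibre suffice.
\end{theorem}

A deeper restriction in \cite{ST} is that $X_0$ is smooth. A $K$-semistable Fano manifold always degenerates to a K\"ahler--Einstein variety, but that variety may be singular, and line bundles need not extend to it. Our method handles both difficulties. Write $\alpha\le\beta$ if $\beta-\alpha$ is nef.

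\begin{theorem}\label{thm:fano}
For every $n$ there is $\ep_n>0$ with the following property. Let $X$ be any Fano manifold of dimension $n$, and let $\kappa$ be a K\"ahler class with
$$(1-\ep_n)\,c_1(X)\le\kappa\le(1+\ep_n)\,c_1(X).$$
Then $X$ has a cscK metric in $\kappa$ if and only if $(X,\kappa)$ is $K$-polystable. If $(X,c_1(X))$ is $K$-semistable, then $X$ has an extremal metric in $\kappa$ if and only if $(X,\kappa)$ is relatively $K$-polystable.
\end{theorem}

For $\kappa=c_1(X)$ the first statement is the theorem of Chen--Donaldson--Sun and Tian, in the equivariant form of Datar--Sz\'ekelyhidi (\cite{CDS,Tian,DS}). We use that theory as an input. Near a singular variety, the closest earlier results concern K\"ahler--Einstein metrics on smoothings (\cite{SSY,LWX}), the openness of coercivity of the Mabuchi functional in klt families without continuous automorphisms (\cite{PTT}), and the passage of coercivity to resolutions (\cite{BJT}). In our situation the automorphism group jumps and existence is not an open condition. In Section \ref{sec:example} we exhibit a Fano threefold that has no K\"ahler--Einstein metric, but has a cscK metric in every class near $c_1$ that is not proportional to $c_1$.

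\begin{remark}
Theorem \ref{thm:fano} is deduced from Theorem \ref{thm:klt}, which allows an arbitrary polarised klt central fibre under two assumptions on minimisers of the Mabuchi functional. We verify those assumptions for K\"ahler--Einstein Fano varieties. We do not prove them for general singular cscK varieties.
\end{remark}

The proof is variational, and uses neither the linearised equation nor a K\"ahler form on the base. In Section \ref{sec:compact} we prove compactness in families for potentials of bounded entropy. This follows the strategy of Pan--T\^o--Trusiani \cite{PTT}, but over a base of any dimension and with a degenerating class. In Section \ref{sec:reduction} we descend the Mabuchi functional of $X_b$ by steps of length one, and show that after each step an element of $G$ brings the potential back to a fixed bounded region. This is a discrete analogue of the stability of the Calabi flow in \cite{CS}. Coercivity then becomes a growth condition on $G$, which Section \ref{sec:solve} identifies with polystability. Section \ref{sec:fano} treats classes that do not extend, by passing to crepant models of the central fibre.

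\section{Energy functionals, stability and local models}

\subsection{The Mabuchi functional}\label{sec:mabuchi}
Let $X$ be a compact klt variety of dimension $n$. Let $\om$ be a K\"ahler form, or the pullback of one by a crepant birational morphism. We put $dd^c=\frac{i}{2\pi}\partial\bar\partial$, $\om_\phi=\om+dd^c\phi$ and $\MA(\phi)=\om_\phi^n/[\om]^n$. A smooth Hermitian metric on $-K_X$ determines a probability measure $\mu$ and a curvature form $\rho$. For a closed $(1,1)$-form $\theta$, let $E$ and $E^\theta$ be the primitives of $\MA(\phi)$ and $n\theta\wedge\om_\phi^{n-1}/[\om]^n$ that vanish at $0$. In particular
$$E^{dd^cf}(\phi)=\int f\,(\MA(\phi)-\MA(0)).$$
Let $\cE^1$ be the space of finite energy potentials, $d$ its $L^1$ Darvas distance, and $\cE=\cE^1\cap\{E=0\}$. Up to a constant, the Mabuchi functional on $\cE$ is
$$\cM(\phi)=\Ent(\MA(\phi)|\mu)-E^\rho(\phi).$$
We call the first term the entropy of $\phi$. It is given by
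\begin{equation}\label{eq:ent}
\Ent(\nu|\mu)=\sup_f\Big(\int f\,d\nu-\log\int e^f d\mu\Big),
\end{equation}
where $f$ ranges over either continuous or bounded measurable functions. Hence it is lower semicontinuous in the pair $(\nu,\mu)$.

By \cite{Dar,DNG} there is a dimensional constant $C_n$ with
\begin{equation}\label{eq:darvas}
C_n^{-1}d(\phi,\psi)\le\int|\phi-\psi|\,(\MA(\phi)+\MA(\psi))\le C_nd(\phi,\psi).
\end{equation}
If $\pm\theta\le A\om$ and $\phi,\psi$ lie within distance $R$ of $0$, then
\begin{equation}\label{eq:holder}
|E^\theta(\phi)-E^\theta(\psi)|\le A\,C(n,R)\,d(\phi,\psi)^{\gamma_n},\qquad\gamma_n>0 .
\end{equation}
Indeed, the left side is at most a dimensional multiple of $A\int|\phi-\psi|\MA(\frac{\phi+\psi}3)$. Write $|\phi-\psi|=(m-\phi)+(m-\psi)$ with $m=\max(\phi,\psi)$. The measure in the two terms can be replaced by $\MA(\phi)$ and $\MA(\psi)$ using integration by parts and \cite[Lemma 1.9]{BBEGZ}, whose constant is dimensional.

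A functional is \emph{coercive modulo} a group $H$ if it is bounded below by $\delta\inf_{h\in H}d(h\phi,0)-C$ for some $\delta>0$. For a Hamiltonian Killing field $\xi$, let $h_\xi$ be the function of mean zero with $L_{J\xi}\om=dd^ch_\xi$, and let $h_{\xi,\phi}$ be the same for $\om_\phi$. With $L_{J\xi}\mu=-h'_\xi\mu$, the Futaki invariant and the Futaki--Mabuchi form are
\begin{equation}\label{eq:fut}
\Fut(\xi)=-\frac1{[\om]^n}\int\big(nh_\xi\,\rho\wedge\om^{n-1}+h'_\xi\,\om^n\big),\qquad
\langle\zeta,\xi\rangle=\int h_\zeta h_\xi\MA(0).
\end{equation}

When $X$ is smooth and $\om$ is K\"ahler we use the following known facts.
\begin{enumerate}[(F1)]
\item Any two points of $\cE$ are joined by a finite energy geodesic. Along these geodesics $d$, $\cM$ and $E^\om$ are convex, and $E^\om$ is affine only along constant ones. The functional $\cM$ is lower semicontinuous, and bounded subsets of its sublevel sets are relatively compact (\cite{BB,BDL1,BBEGZ}).
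\item Minimisers of $\cM$ are smooth cscK potentials. They exist if and only if $\cM$ is coercive modulo $\Aut_r(X)$ (\cite{BDL2,CC}).
\item Let $T\subset\Aut_r(X)$ be a compact torus preserving $\om$ and $\mu$, and let $\zeta\in\ft$. On the space $\cE^T$ of invariant potentials, $h_{\zeta,\phi}\MA(\phi)$ has a primitive $E_\zeta$ with $E_\zeta(0)=0$. It is affine along geodesics and Lipschitz with constant $\max|h_\zeta|$. Put $\cM^\zeta=\cM+E_\zeta$. Suppose that $T$ is maximal and that $\zeta$ is the \emph{extremal field}, defined by $\Fut+\langle\zeta,\cdot\rangle=0$ on $\ft$. Then $[\om]$ contains an extremal metric if and only if $\cM^\zeta$ is coercive on $\cE^T$ modulo $T^\C$ (\cite{BB,He,AJL,DJL}).
\end{enumerate}

\subsection{$K$-stability}
Test configurations are normal and relatively K\"ahler, as in \cite{DR,SD}. Fix a maximal compact torus $T\subset\Aut_r(X)$, with extremal field $\zeta$.

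\begin{definition}
$(X,\kappa)$ is \emph{$K$-polystable} if $\DF\ge0$ for all $T$-equivariant test configurations, with equality only for products. It is \emph{relatively $K$-polystable} if the same holds for the relative invariant $\DF_T$.
\end{definition}

These conditions are necessary for the existence of a cscK, respectively extremal, metric (\cite{Der} and \cite[Appendix]{SD}). Our concern is sufficiency, so restricting to equivariant test configurations makes the results stronger. In particular, Theorem \ref{thm:main} contains the existence statement of \cite{ST}.

Consider a $\Q$-Gorenstein test configuration with klt central fibre, on which $e^{-t}\in\C^*$ acts by $\exp(tJ\xi)$. Up to a positive factor, $\DF$ and $\DF_T$ are $\Fut(\xi)$ and $\Fut(\xi)+\langle\zeta,\xi\rangle$, computed on the central fibre.

\subsection{Deformation theory}\label{sec:models}
We treat two kinds of \emph{local models} at once. In both, $K$ is a compact connected group, $G=K^\C$, and $V$ is a unitary representation of $K$. From now on $B$ is the part of a $K$-invariant analytic set lying in a small closed ball $\{|b|\le r\}\subset V$, and it carries a $K$-equivariant family $\cX=(X_b)$. There is a compact set $S\subset B\times P$ of parameters $s=(b,p)$, with base point $s_0=(0,p_0)$. The fibres carry $K$-equivariant continuous families $\om_s,\mu_b,\rho_b$ as in Section \ref{sec:mabuchi}, with $\pm\rho_b\le C\om_s$. We write $\cE_s$ and $\cM_s$ for the resulting spaces and functionals, and we shrink $r$ and $P$ when needed.

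\smallskip
\emph{The Kuranishi model.} Let $X_0=(M,J_0)$ carry a cscK metric $\om_0$, and let $K$ be its connected group of Hamiltonian isometries. Kuranishi's construction gives a $K$-equivariant holomorphic family of Beltrami forms $\beta(b)$, for small $b\in V$, with harmonic part $b$ and $\bar\partial^*\beta(b)=0$. The corresponding almost complex structure $J_b$ is integrable exactly on $B$. The construction of Kodaira and Spencer extends $\om_0$ to a continuous family of K\"ahler metrics on the $X_b$. It is canonical, hence equivariant. Let $P$ be a closed ball about $p_0=[\om_0]$ in $H^2(M,\R)$, and $S=\{(b,p):p\in H^{1,1}(X_b)\}$. Let $\om_s$ be the harmonic representative of $p$ on $X_b$, which is a K\"ahler form, and let $\mu_b=\om_0^n/[\om_0]^n$. Every $s\in S$ is called \emph{regular}.

\smallskip
\emph{Projective models.} Here $K$ acts unitarily on each factor of $\mathbf P=\P^{N_0}\times\dots\times\P^{N_\ell}$. The set $B$ is a neighbourhood of $0$ in a reduced, locally closed, $G$-invariant subvariety $\hat B\subset V$. The family $\cX\subset\hat B\times\mathbf P$ is $G$-invariant, with image $\cY\subset\hat B\times\P^{N_0}$. We require:
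\begin{enumerate}[(a)]
\item $\cX$ and $\cY$ are flat $\Q$-Gorenstein families of klt varieties, and $\cX\to\cY$ is crepant and birational on each fibre;
\item no $X_b$ projects into a hyperplane of a factor of $\mathbf P$;
\item the stabiliser $\fg_b$ maps isomorphically onto the Lie algebra of $\Aut_r(X_b)$, the largest connected linear subgroup of $\Aut(X_b)$.
\end{enumerate}
Let $P$ be a compact neighbourhood of $p_0=0$ in $[0,1]^\ell$, and $S=B\times P$. If $\theta_i$ are the Fubini--Study forms, let $\om_s$ be the restriction of $\theta_0+\sum_{i\ge1}p_i\theta_i$. Take $\mu_b,\rho_b$ from a smooth invariant metric on $-K_{\cY/\hat B}$. We call $s$ \emph{regular} if $X_b$ is smooth and all $p_i>0$. Note that $\cM_{(b,p_0)}$ is the Mabuchi functional of $(Y_b,\cO(1))$.

\smallskip
For $g=ke^{i\xi}$ with $k\in K$ and $\xi\in\fk$, put $|g|=|\xi|$, using an invariant norm. This is the distance from $K$ to $Kg$ in the non-positively curved space $K\backslash G$, on which $Kg\mapsto|gb|^2$ is convex. An invariant linear form $F$ on $\fk$ is identified with the homomorphism $ke^{i\xi}\mapsto F(\xi)$.

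\begin{proposition}\label{prop:model}
In either model the following hold.
\begin{enumerate}
\item If $s=(b,p)\in S$ and $|gb|\le r$, then $gs:=(gb,p)\in S$, and there is an isomorphism $g:(X_b,[\om_s])\to(X_{gb},[\om_{gs}])$. These isomorphisms are continuous in $(g,b)$ and compatible with composition.
\item Property (c) holds.
\item There are an invariant linear form $F_p$ and an invariant inner product $\langle\cdot,\cdot\rangle_p$ on $\fk$, rational in $p$, that restrict on $\fk_b$ to the invariants \eqref{eq:fut} of $(X_b,\om_s)$ for every $s=(b,p)\in S$.
\end{enumerate}
\end{proposition}

\begin{proof}
In a projective model only (3) needs proof. Define $F_p$ and $\langle\cdot,\cdot\rangle_p$ on $X_0$. For a torus $T\subset K$ and rational $p$ with all $p_i>0$, the invariants \eqref{eq:fut} on $\ft$ are determined by the weights of $T$ on sections of high powers of the polarisation. By flatness they are locally constant on $\hat B^T$, and by continuity this holds for all $p$. There are finitely many subspaces $V^T$ up to the action of $K$. So for small $r$, each $B^T$ lies in the connected component of $0$ in $\hat B^T$.

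Now consider the Kuranishi model. For $r'$ slightly larger than $r$, the set $\Omega=\{g:|gb|<r'\}$ retracts onto $K$ by convexity. By the identity principle, $J_{gb}$ is integrable for all $g\in\Omega$. The group $K$ acts holomorphically on the pulled back family $\Omega\times M$. The complexified infinitesimal action is a flat holomorphic connection over $\Omega$. Its monodromy is trivial, since it is trivial along $K$. Parallel transport gives the isomorphisms in (1), and they are isotopic to the identity of $M$. Explicitly, $\xi+i\eta\in\fg$ acts along $X_b$ by the vector field whose component on $M$ is $\xi+J_b\eta$.

For (2), let $v$ be a vector field on $M$, and let $\dot\beta$ be the variation of $\beta(b)$ corresponding to $L_vJ_b$. Consider the linear conditions
$$\bar\partial^*\dot\beta=0,\qquad\int_M\gamma(v)\,\om_0^n=0\quad\text{for all }\gamma\in H^0(X_b,\Omega^1).$$
The first is elliptic, and both vary continuously with $b$ since $h^{1,0}$ is constant. A holomorphic field has a zero exactly when all holomorphic $1$-forms vanish on it. So the holomorphic solutions form the Lie algebra of $\Aut_r(X_b)$, and at $b=0$ the whole solution space is $\fg$. For small $b$ the solution space therefore has dimension at most $\dim\fg$. It contains the fields $\xi+J_b\eta$, because they move $J_b$ within the slice and $\xi,\eta$ are Hamiltonian for $\om_0$. So it consists of these fields. Such a field is holomorphic exactly when $(\xi+i\eta)b=0$.

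For (3), the action on $(M,\om_0)$ is Hamiltonian, hence equivariantly formal. So $p$ has a unique lift $\tilde p\in H^2_K(M,\R)$ with $\int_M\tilde p^{\,n+1}=0$. For the group $K_b$, the pairs $(\om_s,h)$ and $(\rho_b,h')$ represent $\tilde p$ and $c_1^K(M)$ in the Cartan model. Thus the invariants \eqref{eq:fut} are universal multiples of $\int_Mc_1^K(M)\,\tilde p^{\,n}/\int_Mp^n$ and $\int_M\tilde p^{\,n+2}/\int_Mp^n$. These are invariant polynomials on all of $\fk$.
\end{proof}

Define $u_{g,s}\in\cE_s$ by $g^*\om_{gs}=\om_s+dd^cu_{g,s}$. Then $g\phi:=(\phi-u_{g,s})\circ g^{-1}$ is an isometry $\cE_s\to\cE_{gs}$, and
\begin{equation}\label{eq:u}
d(g\phi,0)=d(\phi,u_{g,s}),\qquad u_{g'g,s}=u_{g,s}+u_{g',gs}\circ g .
\end{equation}
We will use two conditions, which involve only the unperturbed class $p_0$.
\begin{itemize}
\item[(C)] $\cM_{s_0}$ has a minimiser, and for some $R_0$ every minimiser lies within distance $R_0$ of some $u_{g,s_0}$.
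\item[(U)] If $(b,p_0)\in S$, $0\in\overline{Gb}$ and $\cM_{(b,p_0)}$ has a minimiser, then $b=0$.
\end{itemize}

\section{Compactness in families}\label{sec:compact}

Put $\sigma_b=\mu_b$ in the Kuranishi model, and $\sigma_b=(\sum_i\theta_i)^n|_{X_b}$ in a projective model. The next two lemmas extend estimates of \cite{DGG} from a disc to an arbitrary base. The first is proved in Appendix \ref{app}.

\begin{lemma}\label{lem:Lp}
There is $\ep>0$ such that the density of $\mu_b$ is bounded in $L^{1+\ep}(\sigma_b)$, uniformly for $b\in B$.
\end{lemma}

The currents $[X_b]$ vary continuously, so $\sigma_b$ does not concentrate near the singular points of the fibres. By the lemma, neither does $\mu_b$. Near a smooth point of a fibre the family is holomorphically a product. This gives a meaning to $L^1_{loc}$ convergence on $X_b^{\rm reg}$ of functions on $X_{b_j}$, when $b_j\to b$.

\begin{lemma}\label{lem:skoda}
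If $s_j\to s=(b,p)$ and $\phi_j$ is $\om_{s_j}$-psh with $\sup\phi_j=0$, then a subsequence converges in $L^1_{loc}$ to an $\om_s$-psh function. There are $\alpha,C>0$ such that for all $s\in S$ and all $\om_s$-psh $\phi$ with $\sup\phi=0$,
\begin{equation}\label{eq:alpha}
\int e^{-\alpha\phi}\,(d\mu_b+d\sigma_b)\le C .
\end{equation}
If moreover $s$ is regular and $A\ge1$, then
\begin{equation}\label{eq:MT}
\int e^{-\alpha A\phi}d\mu_b\le C\exp\big(-\alpha(n+1)A^{n+1}E(\phi)\big).
\end{equation}
\end{lemma}

\begin{proof}
Each $x\in X_b$ has a neighbourhood $U\subset\cX$ with a holomorphic map $q$ to a polydisc $D\subset\C^n$ that is finite and of bounded degree on each $U\cap X_{b_j}$. One takes local coordinates in the Kuranishi model, and a general linear projection in a projective one. Write $\om_{s_j}=dd^c\chi_j$ there, with $\chi_j\le0$ uniformly bounded. The maximum $v_j$ and the sum $v_j'$ of $\phi_j+\chi_j$ over the fibres of $q$ are psh on $D$.

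First let $x$ be a limit of points where $\phi_j=0$. Then $v_j$ does not tend to $-\infty$ locally uniformly, so a subsequence is bounded in $L^1_{loc}(D)$. Looking over a ball that avoids the branch locus, we see that $\phi_j$ does not tend to $-\infty$ locally uniformly on $X_b^{\rm reg}$. As $X_b^{\rm reg}$ is connected, a subsequence converges in $L^1_{loc}$. The limit extends to $X_b$ by normality.

It follows, for every $x$, that $v_j'$ is bounded in $L^1_{loc}(D)$. By Skoda's theorem, $e^{-\alpha v_j'}$ is bounded in $L^1$ near $q(x)$ for some $\alpha>0$. We have $v_j'\circ q\le\phi_j$, and near $x$ the measure $\sigma_{b_j}$ is dominated by finitely many measures $q^*dV$. So $\int e^{-\alpha\phi_j}d\sigma_{b_j}$ is bounded along the subsequence, for some $\alpha>0$. Hence no sequence satisfies $\int e^{-\phi_j/j}d\sigma_{b_j}\ge j$. This proves \eqref{eq:alpha} for $\sigma_b$. Lemma \ref{lem:Lp} and H\"older's inequality give it for $\mu_b$.

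For \eqref{eq:MT} we use envelopes, as in \cite{DGL}. By decreasing approximation we may take $\phi$ smooth. Let $u$ be the largest $\om_s$-psh function below $A\phi$. Then $\MA(u)\le A^n\mathbf 1_{\{u=A\phi\}}\MA(\phi)$, and so
$$-\sup u\le-\int u\MA(u)\le-A^{n+1}\int\phi\MA(\phi)\le-(n+1)A^{n+1}E(\phi).$$
Now apply \eqref{eq:alpha} to $u-\sup u$.
\end{proof}

For $\phi\in\cE_s$ we have $0\le\sup\phi\le\int(\sup\phi-\phi)\MA(\phi)$. So \eqref{eq:ent} and \eqref{eq:alpha} give, uniformly in $s$,
\begin{equation}\label{eq:entd}
d(\phi,0)\le2\sup\phi\le C\big(1+\Ent(\MA(\phi)|\mu_b)\big).
\end{equation}
For regular $s$, let $\psi_s\in\cE_s$ be Yau's solution of $\MA(\psi_s)=\mu_b$. By \eqref{eq:entd} and \eqref{eq:holder}, both $d(\psi_s,0)$ and $\cM_s(\psi_s)$ are uniformly bounded.

\begin{proposition}\label{prop:compact}
Let $s_j$ be regular parameters converging to $s=(b,p_0)$.
\begin{enumerate}
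\item If $\phi_j\in\cE_{s_j}$ have bounded entropy, then a subsequence converges in $L^1_{loc}$ to some $\phi\in\cE_s$, with $\cM_s(\phi)\le\liminf\cM_{s_j}(\phi_j)$. If $b=0$, then also
$$\limsup d(\phi_j,u_{g,s_j})\le C_n^2\,d(\phi,u_{g,s_0})\qquad\text{for all }g\in G.$$
\item Every $\phi\in\cE_s$ of finite entropy is such a limit, along a subsequence, with $\cM_{s_j}(\phi_j)\to\cM_s(\phi)$.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) By \eqref{eq:entd} and Lemma \ref{lem:skoda} we may assume that $\phi_j\to\phi$ in $L^1_{loc}$. Moreover $\phi_j$ is bounded in $L^2(\sigma_{b_j})$, and $e^{A|\phi_j|}$ is bounded in $L^2(\mu_{b_j})$ for each $A$. This uniform integrability justifies the limits in $j$ below, and shows that $e^{-A\phi}\in L^1(\mu_b)$.

Let $Z$ be $M$ or $\P^{N_0}$, according to the model. There are smooth functions $f_k$ on $Z$ that decrease to $\phi$ on $X_b$, each of which is $\om_{s_j}$-psh for large $j$. In the Kuranishi model, take strictly $\om_s$-psh approximants. In a projective model $\phi$ descends to $Y_b$, and by \cite{CGZ} it is the decreasing limit on $Y_b$ of smooth $\theta_0$-psh functions on $\P^{N_0}$. These work because $\om_{s_j}\ge\theta_0$.

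Concavity of $E$ gives $E_{s_j}(f_k)\ge\int(f_k-\phi_j)\MA_{s_j}(f_k)$. In the limit $E_s(f_k)\ge0$. Hence $\phi\in\cE^1$ and $d(f_k,\phi)\to0$. Let $\Lambda$ bound the entropies. By \eqref{eq:darvas} and \eqref{eq:ent}, for every $A>0$,
$$C_n^{-1}\limsup_jd(\phi_j,f_k)\le\int(f_k-\phi)\MA_s(f_k)+\frac1A\Big(\Lambda+\log\int e^{A(f_k-\phi)}d\mu_b\Big).$$
The right side tends to $\Lambda/A$ as $k\to\infty$. Therefore
\begin{equation}\label{eq:approx}
\lim_k\limsup_jd(\phi_j,f_k)=0 .
\end{equation}

For fixed $k$, the energies of $f_k$ are fibre integrals of smooth forms, so they converge as $j\to\infty$. By \eqref{eq:approx} and \eqref{eq:holder} we get $E(\phi)=0$ and $E^\rho(\phi_j)\to E^\rho(\phi)$. Taking $\theta=dd^cf$ with $f\in C^\infty(Z)$, we also get $\MA(\phi_j)\to\MA(\phi)$ weakly on $Z$. Pushing forward to $Z$ does not change the entropies, so the inequality for $\cM$ follows from \eqref{eq:ent}. Finally, the integral in \eqref{eq:darvas} for the pair $(f_k,u_{g,s_j})$ converges as $j\to\infty$. With \eqref{eq:approx} this gives the last assertion.

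(2) Approximate the density of $\MA(\phi)$ with respect to $\mu_b$, in $L^1$ and in entropy, by positive smooth functions on $Z$. Since $\mu_{b_j}\to\mu_b$, a diagonal argument gives smooth positive probability measures $\nu_j\to\MA(\phi)$ whose entropies converge to that of $\phi$. Solve $\MA(\phi_j)=\nu_j$ in $\cE_{s_j}$ and apply (1). The limit has the same Monge--Amp\`ere measure as $\phi$, so it equals $\phi$.
\end{proof}

\section{Reduction to a finite dimensional problem}\label{sec:reduction}

Fix a torus $T\subset K$, possibly trivial. Its centraliser $G^T$ is connected and reductive. In this section $b$ is fixed by $T$, and $\zeta\in\ft$. Put $F^\zeta_p=F_p+\langle\zeta,\cdot\rangle_p$, a homomorphism $G^T\to\R$.

\subsection{The Mabuchi functional along an orbit}
Let $g\in G^T$ with $|gb|\le r$. Write $u=u_{g,s}$ and $g^*\mu_{gb}=e^{-w}\mu_b$, so that $g^*\rho_{gb}=\rho_b+dd^cw$. A change of variables gives
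\begin{equation}\label{eq:c}
\cM^\zeta_s(\phi)=\cM^\zeta_{gs}(g\phi)+c(g,s),\qquad c(g,s)=E_\zeta(u)-E^{\rho_b}(u)-\int w\MA(u).
\end{equation}
The function $c$ is continuous, being a sum of fibre integrals of smooth forms. It vanishes for $g\in K$ and satisfies $c(g'g,s)=c(g',gs)+c(g,s)$. If $\xi b=0$, then $c(e^{it\xi},s)$ is linear in $t$, with slope $F_p^\zeta(\xi)$ by \eqref{eq:fut}. In particular, (C) implies $F_{p_0}=0$.

\begin{lemma}\label{lem:sublinear}
Fix $s$ and $\zeta$. For every $\delta>0$ there is $C$ such that $|c(g,s)-F_p^\zeta(g)|\le\delta|g|+C$ for all $g\in G^T$ with $|gb|\le r$.
\end{lemma}

\begin{proof}
We may take $g=e^{it\eta}$ with $|\eta|=1$ and $t\geq 0$. By convexity, $b_\tau=e^{i\tau\eta}b$ stays in $B$ for $0\le\tau\le t$. The function $|b_\tau|^2$ has bounded first derivative, and its second derivative is $4|\eta b_\tau|^2$. Also $|\eta b_\tau|$ changes by a bounded factor over a unit interval. Hence $\sum_{m}|\eta b_m|^2\le C$, where the sum is over integers $0\le m\le t$.

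The function $(b',\eta)\mapsto|c(e^{i\eta},(b',p))-F^\zeta_p(\eta)|$ is continuous on a compact set and vanishes where $\eta b'=0$. So it is at most $\delta+C_\delta|\eta b'|^2$. Sum this over $b'=b_m$, using the cocycle identity.
\end{proof}

\begin{lemma}\label{lem:proper}
After shrinking the model, for each $s\in S$ there are $\delta,C>0$ with $d(u_{g,s},0)\ge\delta|g|-C$ for all $g\in G$ with $|gb|\le r$.
\end{lemma}

\begin{proof}
By \eqref{eq:darvas} and \eqref{eq:alpha}, it suffices to show that $\sup u_{g,s}\ge\delta t-C$ for $g=e^{it\eta}$ with $|\eta|=1$.

In the Kuranishi model, let $x\in M$ maximise $h_\eta$ on $(X_0,\om_0)$. Then $\eta(x)=0$, so $x$ is fixed by the flow of the fields $J_{b'}\eta$. We have $u_{e^{i\eta},s_0}(x)=h_\eta(x)\ge2\delta$ for some $\delta>0$ independent of $\eta$. After shrinking, $u_{e^{i\eta},s'}(x)\ge\delta$ for all $s'$. Now sum using \eqref{eq:u}.

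In a projective model, $u_{g,s}=\tilde u_g-E_s(\tilde u_g)$, where
$$\tilde u_g=\log\frac{|gz_0|^2}{|z_0|^2}+\sum_{i\ge1}p_i\log\frac{|gz_i|^2}{|z_i|^2}.$$
Write $\max_{\mathbf P}\tilde u_{e^{it\eta}}=t\,m_p(\eta)$. Keep in each $|gz_i|^2$ only one coordinate of top weight. By (b), irreducibility of $X_b$ and compactness of the set of unit linear forms, we get $\sup_{X_b}\tilde u_g\ge t\,m_p(\eta)-C$. On the other hand $E_{s_0}(\tilde u_{e^{i\eta}})<m_{p_0}(\eta)$. Otherwise $Y_0$ would lie in an eigenspace of $\eta$, contrary to (c). After shrinking, $E_{(b',p)}(\tilde u_{e^{i\eta}})\le m_p(\eta)-\delta$ for all $b',p,\eta$. Summing gives $E_s(\tilde u_g)\le t(m_p(\eta)-\delta)+C$.
\end{proof}

\subsection{Trapping almost minimisers}
Let $s$ be regular. The minimum of $\cM_s$ on a closed ball of $\cE_s$ with $T$-invariant centre, if finite, is attained at a $T$-invariant point. Indeed, by (F1) the minimisers form a compact convex invariant set, on which $E^{\om_s}$ has a unique minimum.

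For $\phi\in\cE_s^T$ of finite entropy, put
$$\Delta^\zeta(\phi)=\cM_s^\zeta(\phi)-\min\{\cM_s^\zeta(\psi):\psi\in\cE_s^T,\ d(\phi,\psi)\le1\}.$$
By \eqref{eq:c} this is unchanged by the action of $G^T$, and by (F3) we have $|\Delta^\zeta-\Delta^0|\le C|\zeta|$. Convexity gives
\begin{equation}\label{eq:almost}
\cM^\zeta_s(\phi)\le\cM_s^\zeta(\psi)+\Delta^\zeta(\phi)\max(1,d(\phi,\psi))
\end{equation}
for all $\psi\in\cE^T_s$. When $\zeta=0$ this holds for all $\psi\in\cE_s$, by the previous paragraph.

Assume (C). We claim that there is $R_1\ge R_0$ such that each $T$-invariant minimiser $\phi$ of $\cM_{s_0}$ lies within $R_1$ of some $u_{g',s_0}$ with $g'\in G^T$. Choose $g$ as in (C). Then $d(u_{gt,s_0},u_{g,s_0})\le2R_0$ for $t\in T$. By Lemma \ref{lem:proper}, the $T$-orbit of $Kg$ in $K\backslash G$ has uniformly bounded diameter. Its circumcentre $Ke^{i\xi}$ is fixed by $T$, so $g'=e^{i\xi}$ lies in $G^T$. Since $|g'g^{-1}|$ is uniformly bounded, the claim follows.

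Put $R=C_n^2R_1+1$. Call $\phi\in\cE_s^T$ \emph{centred} if $d(g\phi,0)\le R$ for some $g\in G^T$ with $|gb|\le r$.

\begin{lemma}\label{lem:trap}
Assume (C) and (U). There is $\ep>0$ such that the following hold for all regular $s$ near $s_0$ and all small $\zeta$.
\begin{enumerate}
\item If $\Delta^\zeta(\phi)\le\ep$ and $\phi$ is within distance $1$ of a centred potential, then $\phi$ is centred.
\item There is a centred $\phi$ with $\Delta^\zeta(\phi)\le\ep$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Suppose not, and take counterexamples with $(s,\zeta,\ep)\to(s_0,0,0)$. After acting by $G^T$, we get regular $s_j=(b_j,p^j)$ and non-centred $\phi_j\in\cE^T_{s_j}$ with
$$d(\phi_j,0)\le R+1,\qquad\Delta^0(\phi_j)\to0 .$$
The orbits $Gb_j$ contain points tending to $0$, and we may assume $s_j\to s=(b,p_0)$. Every invariant polynomial takes the same value at $b$ and at $0$. Hence $0\in\overline{Gb}$.

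By \eqref{eq:almost} with $\psi=\psi_{s_j}$, and \eqref{eq:holder}, the $\phi_j$ have bounded entropy. Let $\phi$ be a limit as in Proposition \ref{prop:compact}. It is $T$-invariant. Apply \eqref{eq:almost} to the sequences of Proposition \ref{prop:compact}(2), which are bounded by \eqref{eq:entd}. This shows that $\phi$ minimises $\cM_s$ on $\cE_s$. By (U), $b=0$. So $d(\phi,u_{g,s_0})\le R_1$ for some $g\in G^T$. Then $gb_j\to0$ and $\limsup d(g\phi_j,0)\le C_n^2R_1<R$. Thus $\phi_j$ is centred for large $j$, a contradiction.

(2) Let $\phi_s$ be a $T$-invariant minimiser of $\cM_s$ on the ball of radius $R$ about $0$. By (C), $\cM_{s_0}$ has a minimiser within $R_0$ of $0$. Proposition \ref{prop:compact} gives, as $s\to s_0$,
$$\limsup\cM_s(\phi_s)\le\min\cM_{s_0}\le\liminf\min_{d(\psi,0)\le R+1}\cM_s(\psi).$$
Hence $\Delta^0(\phi_s)\to0$.
\end{proof}

\subsection{The finite dimensional problem}
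Let $H$ be the stabiliser of $b$ in $G^T$, and put $\|g\|=\min_{h\in H}|gh|$. For a real function $F$, consider the condition that for some $\delta,C>0$,
\begin{equation}\label{eq:P}
F(g)\ge\delta\|g\|-C\qquad\text{for all }g\in G^T\text{ with }|gb|\le r .
\end{equation}

\begin{proposition}\label{prop:reduction}
Let $s$ be regular. If $\cM^\zeta_s$ is coercive on $\cE_s^T$ modulo $H$, then $F_p^\zeta$ satisfies \eqref{eq:P}. Under (C) and (U), the converse holds for all $(s,\zeta)$ in a neighbourhood of $(s_0,0)$.
\end{proposition}

\begin{proof}
Write $c=c(\cdot,s)$, $F=F^\zeta_p$ and $\cM=\cM_s^\zeta$. On $H$, the difference $c-F$ is a homomorphism of sublinear growth by Lemma \ref{lem:sublinear}, so it vanishes. Thus $c-F$ is right $H$-invariant, and Lemma \ref{lem:sublinear} holds with $\|g\|$ in place of $|g|$. Hence $F$ satisfies \eqref{eq:P} if and only if $c$ does.

Suppose that $\cM$ is coercive, and put $\phi=g^{-1}\psi_{gs}$. Then $\cM(\phi)\le c(g)+C$. Also $d(h^{-1}\phi,u_{gh,s})\le C$ for all $h\in H$. Coercivity and Lemma \ref{lem:proper} now give \eqref{eq:P} for $c$.

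Conversely, assume \eqref{eq:P} and the conclusions of Lemma \ref{lem:trap}. The homomorphism $c|_H$ is bounded below, so it vanishes and $\cM$ is $H$-invariant. If $\phi$ is centred by $g$, then \eqref{eq:c} and \eqref{eq:holder} give $c(g)\le\cM(\phi)+C$. This bounds $\|g\|$. Therefore
\begin{equation}\label{eq:bounded}
\text{the centred potentials in any sublevel set of $\cM$ are bounded modulo $H$.}
\end{equation}

Take $\phi_0$ from Lemma \ref{lem:trap}(2). Let $\phi_{k+1}$ minimise $\cM$ on the unit ball of $\cE_s^T$ about $\phi_k$. The midpoint of $\phi_k$ and $\phi_{k+2}$ lies in that ball, so $2\cM(\phi_{k+1})\le\cM(\phi_k)+\cM(\phi_{k+2})$. In other words
$$\Delta^\zeta(\phi_k)=\cM(\phi_k)-\cM(\phi_{k+1})$$
is non-increasing. By Lemma \ref{lem:trap}(1) and induction, every $\phi_k$ is centred. By \eqref{eq:bounded} there are $h_k\in H$ such that $h_k\phi_k$ is bounded. So $\cM(\phi_k)$ is bounded below, and $\Delta^\zeta(\phi_k)\to0$. By \eqref{eq:almost} and (F1), a subsequence of $h_k\phi_k$ converges to a minimiser $\phi_*$. It is centred by Lemma \ref{lem:trap}(1).

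Any other minimiser is joined to $\phi_*$ by a geodesic of minimisers, so it is centred by the same lemma. By \eqref{eq:bounded}, all minimisers lie within some distance $D$ of $H\phi_*$. We conclude as in \cite{DaRu}. If $\cM$ is not coercive, there are $\psi_j$ with
$$t_j:=d(\psi_j,H\phi_*)\to\infty,\qquad d(\psi_j,\phi_*)\le t_j+1,\qquad\cM(\psi_j)=o(t_j).$$
Consider the point at distance $D+2$ from $\phi_*$ on the geodesic to $\psi_j$. By convexity and (F1), these points subconverge to a minimiser at distance at least $D+1$ from $H\phi_*$. This is a contradiction.
\end{proof}

\section{Solving the finite dimensional problem}\label{sec:solve}

\subsection{Polystability and walls}
We state the next lemma for $G$. It applies equally to $G^T$.

\begin{lemma}\label{lem:git}
There are finitely many one-parameter subgroups $\lambda_i$ such that the set of $F$-polystable points of $V$ depends only on the signs of the $F(\lambda_i)$. A point $b$ with $|b|\le r$ is $F$-polystable if and only if \eqref{eq:P} holds, and in that case $G_b$ is reductive.
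\end{lemma}

\begin{proof}
In the cocharacter space of a maximal torus, choose a complete rational simplicial fan such that no weight of $V$ changes sign on any cone. Let the $\lambda_i$ generate its rays. Any $\lambda$ is conjugate to a positive combination of the generators of one cone. If $\lambda$ has a limit at $b$, so do the corresponding conjugates of these generators. Taking the limits under them in succession gives the limit under $\lambda$. So polystability can be tested on the conjugates of the $\lambda_i$, which proves the first claim.

Assume \eqref{eq:P}, and let $\lambda$ have a limit at $b$. Conjugating $\lambda$ within its parabolic subgroup changes neither $F(\lambda)$ nor the orbit of the limit. So we may assume $\lambda(e^{-t})=e^{it\xi}$ with $\xi\in\fk$. By convexity $|e^{it\xi}b|\le|b|$ for $t\ge0$. Then \eqref{eq:P} gives $F(\lambda)\ge0$. If $F(\lambda)=0$, it also shows that $e^{it\xi}b$ stays in a compact subset of $Gb$.

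Conversely, let $b$ be $F$-polystable. The homomorphisms having the same signs as $F$ on the $\lambda_i$ form a relatively open rational cone. So $F$ is a positive combination of functions $\log|\chi|$, for characters $\chi$ such that $b$ is $\log|\chi|$-polystable. It suffices to prove \eqref{eq:P} for each of these.

Such a $\chi$ is trivial on all one-parameter subgroups of $G_b$, hence on its identity component. So the orbit $O$ of $(b,1)\in V\oplus\C_\chi$ has dimension $\dim Gb$. If $O$ is not closed, the Hilbert--Mumford criterion gives $\lambda$ with a limit $(b',z)\in\overline O\setminus O$. The existence of $z$ and polystability force $\chi\circ\lambda=1$ and $b'\in Gb$. This is impossible, as boundary orbits have smaller dimension. So $O$ is closed, and $G_b$ is reductive by Matsushima's criterion.

As $O$ is closed and misses $V\times\{0\}$, the values $|\chi(g)|$ with $|gb|\le r$ are bounded away from $0$. Embed $G$ in a special linear group. For $y\in O$, consider the least matrix norm of an element sending $(b,1)$ to $y$. This function is semialgebraic and bounded on bounded subsets of $O$, so it grows at most polynomially. Taking logarithms gives $\|g\|\le N\log|\chi(g)|+C$ when $|gb|\le r$.
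\end{proof}

\subsection{Existence of metrics and local wall-crossing}

\begin{theorem}\label{thm:local}
In a local model satisfying (C) and (U), conclusions (i)--(iii) of Theorem \ref{thm:main} hold for $(X_b,[\om_s])$ and $F_p$, for all regular $s=(b,p)$ near $s_0$. Only test configurations induced by one-parameter subgroups of $G$ are needed.
\end{theorem}

\begin{proof}
Take first $T$ trivial. By (F2), Propositions \ref{prop:model}(2) and \ref{prop:reduction}, and Lemma \ref{lem:git}, there is a cscK metric exactly when $b$ is $F_p$-polystable.

Now let $T$ be a maximal compact torus of $G_b$. It has a fixed point in the convex set $\{Kg:|gb|\le|b|\}$. So, after moving $b$ in its orbit without increasing its norm, we may assume that $T$ lies in a fixed maximal torus of $K$. It is then the identity component of the common kernel of some weights of $V$. Only finitely many tori arise, so one neighbourhood in Proposition \ref{prop:reduction} serves for all of them. The extremal field $\zeta$ is determined by $F_p^\zeta|_\ft=0$. It is a rational function of $p$, and it vanishes at $p_0$ because $F_{p_0}=0$.

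Let $\lambda(e^{-t})=e^{it\xi}$ be a one-parameter subgroup of $G^T$ with limit $b'$ at $b$. Pull back $\cX$ to the unit disc by $\tau\mapsto\lambda(\tau)b$, and glue it to $X_b\times(\P^1\setminus0)$ using the action. This gives a $T$-equivariant family $\pi:\cT\to\P^1$ with central fibre $X_{b'}$. In a projective model it is clearly a test configuration.

In the Kuranishi model, the class $\tilde p$ induces a class $\cA\in H^2(\cT,\R)$ that has type $(1,1)$ on each fibre. The sheaves $R^i\pi_*\cO$ are trivial vector bundles, as the Hodge structures of the fibres are constant. So $H^2(\cT,\cO)=H^0(R^2\pi_*\cO)$, and the image of $\cA$ in this group is zero. Hence $\cA$ has a closed $(1,1)$ representative. Adding $dd^c$ of a function makes it K\"ahler on the fibres, so $(\cT,\cA)$ is a test configuration.

In both cases $\DF_T$ is a positive multiple of $F_p^\zeta(\lambda)$. If $\cT$ is a product, then $X_{b'}\cong X_b$. By Proposition \ref{prop:model}(2) we then have $\dim G_{b'}=\dim G_b$, so $b'\in Gb$. Write $b'=gb$. The tori $T$ and $g^{-1}Tg$ are conjugate in $G_b$, so we may take $g$ in the normaliser of $T$. The $G^T$-orbits of $b$ and $b'$ then have the same dimension, so $b'\in G^Tb$.

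Relative $K$-polystability thus implies that $b$ is $F^\zeta_p$-polystable for $G^T$. The latter implies that $\cM_s^\zeta$ is coercive modulo $H$ and that $H$ is reductive. As $T^\C$ is a central maximal torus of $H$, it has finite index in $H$. So (F3) gives an extremal metric, which in turn implies relative $K$-polystability. This proves (ii).

If $(X_b,[\om_s])$ is $K$-polystable, then $\zeta=0$, so the metric just found is cscK. This completes (i). For (iii), apply Lemma \ref{lem:git} to $G$ and to the finitely many groups $G^T$. The numbers $F_p(\lambda_i)$ and $F_p^\zeta(\lambda_i)$ are rational in $p$, with denominators that do not vanish at $p_0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The Kuranishi model satisfies (C) by (F2). Let $b$ be as in (U). By (F2), $\cM_{(b,p_0)}$ is coercive modulo $G_b$. The first part of Proposition \ref{prop:reduction} does not use (U), and it shows that $F_{p_0}=0$ satisfies \eqref{eq:P}. So $Gb\cap B$ is compact. It therefore contains $0$, and $b=0$. Now apply Theorem \ref{thm:local}.
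\end{proof}

\section{Singular central fibres and Fano manifolds}\label{sec:fano}

\subsection{Classes that do not extend}
In the next theorem the divisors $D_i$ need not be $\Q$-Cartier.

\begin{theorem}\label{thm:klt}
Let $(\cZ,L)\to W$ be a flat $\Q$-Gorenstein family of polarised klt varieties over a smooth variety. Let $D_1,\dots,D_k$ be Weil divisors on $\cZ$, and let $Y=Z_{w_0}$. Assume:
\begin{itemize}
\item[(C$'$)] $\Aut_r(Y)$ is reductive, and the set of minimisers of the Mabuchi functional of $(Y,L)$ is non-empty and bounded modulo $\Aut_r(Y)$;
\item[(U$'$)] if a $\Q$-Gorenstein test configuration has central fibre $(Y,mL)$ and the Mabuchi functional of its general fibre has a minimiser, then the general fibre is isomorphic to $Y$.
\end{itemize}
Then for all $(w,v)\in W\times\R^k$ near $(w_0,0)$ with $Z_w$ smooth, the class of $L+\sum v_iD_i$ on $Z_w$ contains a cscK (respectively extremal) metric if and only if it is $K$-polystable (respectively relatively $K$-polystable).
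\end{theorem}

\begin{proof}
Write $D_v=\sum v_iD_i$. We may take $W$ affine.

\textbf{Step 1: small modifications.} By inversion of adjunction, $\cZ$ is klt. By \cite{BCHM}, the algebra $\bigoplus_{v\in\mathbb Z^k}\cO_\cZ(D_v)$ is finitely generated. So $\R^k$ is the union of the relative interiors of finitely many rational simplicial cones with the following property. For each cone there is a small projective morphism $f:\cZ'\to\cZ$ such that $D_v$ is $f$-semiample for rational $v$ in the cone, and $f$-ample in its relative interior. It suffices to treat one cone. Being small and projective, $f$ is an isomorphism over the smooth locus of $\cZ$, and so over the smooth fibres.

The fibres of $\cZ'$ are klt, and are crepant and birational over those of $\cZ$. To see this, let $W_1\subset W$ be a smooth divisor with preimage $\cZ_1$. The pair $(\cZ,\cZ_1)$ is plt and $f$ is crepant. An exceptional component of $f^*\cZ_1$ would have discrepancy at most $-1$, so there is none. Hence $(\cZ',f^*\cZ_1)$ is plt. By adjunction, $f^*\cZ_1$ is klt, and is crepant and birational over $\cZ_1$. This argument uses only that $f$ is crepant and birational, so it can be repeated down to a point. Finally, $\cZ'\to W$ is flat, being equidimensional with Cohen--Macaulay total space.

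A crepant birational morphism $X'\to Y'$ of klt varieties identifies their connected automorphism groups. Indeed, vector fields descend because the fibres are connected. They lift because $Y'$ has only finitely many exceptional valuations of discrepancy $0$ (\cite[Proposition 2.36]{KM}). These valuations are therefore invariant, so the lifted fields are regular in codimension one. In particular $X_0:=Z'_{w_0}$ has $\Aut_r(X_0)=\Aut_r(Y)$.

\textbf{Step 2: an embedding.} Let $v^1,\dots,v^{\ell-1}$ be rational generators of the cone. For sufficiently large and divisible $m,m',m''$, put
$$A_0=mf^*L,\qquad A_i=m'(A_0+D_{v^i})\quad(0<i<\ell),\qquad A_\ell=m''\sum_{i<\ell}A_i .$$
On $X_0$ these bundles are globally generated, $A_0$ induces an embedding of $Y$, and $A_\ell$ is very ample. They have no higher cohomology, by Kawamata--Viehweg vanishing. So near $w_0$ their complete linear systems embed the fibres of $\cZ'$ in a product $\mathbf P$. For small $v$ in the relative interior of the cone, $f^*L+D_v$ is a positive multiple of $A_0+\sum_{i\ge1}p_iA_i$, with all $p_i$ small and positive.

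\textbf{Step 3: a projective model.} Let $\hat G=\prod SL_{N_i+1}$, and let $e$ be such that $eK_\cZ$ is Cartier. In the Hilbert scheme of $\mathbf P$, the condition that $eK$ be Cartier in the family is represented by a disjoint union of locally closed subschemes (\cite[Chapter 3]{Kol}). Let $\mathcal H$ be the reduced connected piece through $x_0=[X_0]$. It is $\hat G$-invariant, and a neighbourhood of $w_0$ maps to it. The identity component $G$ of the stabiliser of $x_0$ is isogenous to $\Aut_r(X_0)$, so it is reductive.

We take a slice, as in \cite{Don}. Embed $\mathcal H$ equivariantly in a projective space. A $G$-invariant affine chart centred at $x_0$ is a representation of $G$. In it, let $V$ be an invariant complement to $\hat\fg x_0$. If $\mathfrak q$ is a complement to $\fg$ in $\hat\fg$, then $(\xi,b)\mapsto e^\xi b$ is a local biholomorphism at $0\in\mathfrak q\times V$. So every point of $\mathcal H$ near $x_0$ is equivalent to a point of $\hat B=\mathcal H\cap V$ near $0$. For the same reason $\hat\fg_b=\fg_b$ for $b$ near $0$.

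Shrink $\hat B$ to an invariant neighbourhood of $0$. By semicontinuity, the $X_b$ are still mapped by complete linear systems, which gives (b) and (c). Let $f:\cX\to\hat B\times\P^{N_0}$ now denote the projection. Since klt singularities are rational, $Rf_*\cO_{X_0}=\cO_Y$ and $Rf_*\cO(eK_{X_0})=\cO(eK_Y)$. By cohomology and base change, $f_*\cO_\cX$ and $f_*\cO(eK_{\cX/\hat B})$ are flat and commute with base change near $0$. By Nakayama's lemma the first is $\cO_\cY$, and the second is a line bundle on $\cY$ that pulls back to $\cO(eK_{\cX/\hat B})$. As being klt is an open condition, (a) follows.

Condition (C) is (C$'$). Let $b$ be as in (U). Some one-parameter subgroup sends $b$ to $0$, and the pullback of $\cY$ is a test configuration as in (U$'$). So $Y_b\cong Y$. By Step 1 and (c) we get $\fg_b=\fg$, hence $b=0$. Theorem \ref{thm:local} now applies.
\end{proof}

A K\"ahler--Einstein klt Fano variety $Y$, with $L=-K_Y$, satisfies (C$'$) and (U$'$). Indeed, by \cite[Sections 4 and 5]{BBEGZ} the minimisers are the K\"ahler--Einstein metrics, they form one orbit of $\Aut_r(Y)$, and this group is reductive. A test configuration as in (U$'$) is anticanonically polarised, since $H^1(Y,\cO)=0$. It has $\DF=0$, and its general fibre is K\"ahler--Einstein. So it is a product, by Berman's theorem \cite{Ber}.

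\subsection{Proof of Theorem \ref{thm:fano}}
We use the following results on Fano varieties (\cite{KMM,LWX,LXZ,Xu}). Fano manifolds of dimension $n$ form a bounded family. $K$-semistability is Zariski open, and can be tested equivariantly for a maximal torus. The $K$-semistable klt Fano varieties of given dimension and volume are parametrised by a locally closed subscheme of a Hilbert scheme, which carries a $\Q$-Gorenstein family. Its quotient has a proper good moduli space, whose points are the K\"ahler--Einstein varieties. In particular, after changing the embeddings, any sequence in this subscheme subconverges to a K\"ahler--Einstein variety.

We may assume $n\ge2$. Suppose that $(X_j,\kappa_j)$ are counterexamples, where $\alpha_j=\kappa_j-c_1$ satisfies $\pm\alpha_j\le\ep_jc_1$ and $\ep_j\to0$. We may assume that the $X_j$ lie in one Hilbert scheme, and that they are all $K$-semistable or all $K$-unstable for $c_1$. In the first case we work in the subscheme above, and arrange that $X_j\to Y$ with $Y$ K\"ahler--Einstein. In the second we work in the locus of Fano manifolds.

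Let $W_0$ be a minimal Zariski closed subset containing $X_j$ for infinitely many $j$, and discard the other indices. Then $W_0$ is irreducible, and each of its non-empty open subsets contains $X_j$ for large $j$. Choose a proper, generically finite, surjective map $W\to W_0$ with $W$ smooth, such that a basis of the Picard group of the geometric generic fibre is defined over $\C(W)$. Taking closures gives Weil divisors $D_i$ on the family over $W$. As $h^{0,2}=0$, they give a basis of $H^2$ on every smooth fibre. Lift $X_j$ to $w_j\in W$, and write $\alpha_j=D_{v(j)}$.

We claim that $v(j)\to0$. By the Hodge index theorem,
$$Q(\gamma)=2(\gamma\cdot c_1^{n-1})^2/c_1^n-\gamma^2\cdot c_1^{n-2}$$
is positive definite. Its matrix in the basis $D_i$ does not depend on $j$. The class $\gamma_j=\alpha_j+\ep_jc_1$ satisfies $0\le\gamma_j\le2\ep_jc_1$, so $Q(\gamma_j)\le8\ep_j^2c_1^n$. This proves the claim.

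In the semistable case, a subsequence of $w_j$ converges to a point over $Y$. Theorem \ref{thm:klt} gives a contradiction.

In the unstable case, the geometric generic fibre is $K$-unstable by openness. It has a test configuration $(\cT,\cA)$ with $\DF<0$, equivariant for a maximal torus. After resolving and perturbing $\cA$, we may assume that $\cT$ is smooth and dominates the trivial test configuration. After enlarging $\C(W)$, these data spread out over a non-empty open subset of $W$, on which the torus remains maximal. This subset contains $w_j$ for large $j$. The sum of $(1-\ep_j)\cA$ and the pullback of the nef class $\gamma_j$ is relatively K\"ahler, and defines a test configuration for $(X_j,\kappa_j)$. Its Donaldson--Futaki invariant is computed from intersection numbers, so it is a fixed continuous function of $(\ep_j,v(j))$. It is therefore negative for large $j$. Then $(X_j,\kappa_j)$ is neither $K$-polystable nor cscK, and is not a counterexample. \qed

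\section{An example}\label{sec:example}

For $b\in\C$, let $X_b$ be the blow-up of the quadric
$$\{x_0x_3-x_1x_2=b\,x_4^2\}\subset\P^4$$
along the twisted cubic $t\mapsto[1:t:t^2:t^3:0]$. For $b\ne0$ this is the general Fano threefold $X$ of the Mori--Mukai family 2.26. By \cite[Section 5.10]{Calabi}, $X$ is strictly $K$-semistable with $\Aut_r(X)=\C^*$, and the nodal threefold $X_0$ is $K$-polystable with $\Aut_r(X_0)=(\C^*)^2$. The K\"ahler--Einstein degeneration of $X$ is thus singular, so \cite{ST} does not apply. Let $\mathsf H$ be the hyperplane class and $\mathsf E$ the exceptional divisor. Up to scale the K\"ahler classes are $a\mathsf H-\mathsf E$ with $a>2$, and $c_1(X)$ corresponds to $a=3$.

\begin{proposition}
For $a$ close to $3$, the class $a\mathsf H-\mathsf E$ on $X$ contains a cscK metric if and only if $a\ne3$.
\end{proposition}

\begin{proof}
Let $G=(\C^*)^2$ act on $\P^4$ with weights $(3,1,-1,-3,0)$ and $(0,0,0,0,1)$. It acts on the family over $\hat B=V=\C$. Embed the family by a multiple of $-K$, together with $\mathsf H$ if $a>3$, or with $2\mathsf H-\mathsf E$ if $a<3$. This is a projective model. It satisfies (C) because $X_0$ is K\"ahler--Einstein, and (U) because $X$ is not.

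The first factor of $G$ fixes $b$. It is inverted by the involution $x_0\leftrightarrow x_3$, $x_1\leftrightarrow x_2$, so its Futaki invariant vanishes. By Theorem \ref{thm:local}, it remains to show that $\DF>0$ for the test configuration $b=\tau^2$. Its central fibre is integral. The associated valuation is the order of vanishing along the strict transform of $\{x_4=0\}$, which has class $\mathsf H-\mathsf E$.

We have $\mathsf H^3=2$, $\mathsf H^2\mathsf E=0$, $\mathsf H\mathsf E^2=-3$ and $\mathsf E^3=-7$. So for $L=a\mathsf H-e\mathsf E$ with $a>2e>0$,
$$v:=L^3=2a^3-9ae^2+7e^3 .$$
The class $L-x(\mathsf H-\mathsf E)$ is nef for $0\le x\le e$, and has volume $2(a-x)^3$ for $e\le x\le a$. Hence
$$I:=\int_0^\infty\Vol\big(L-x(\mathsf H-\mathsf E)\big)\,dx=\tfrac12a^4-3ae^3+\tfrac52e^4 .$$
Let $\partial=3\partial_a+\partial_e$ be the derivative in the direction of $-K_X$. By Dervan and Legendre \cite{DL}, $\DF$ is a positive multiple of $v+I\,\partial v/v-\partial I$. This holds for rational $a$, and by continuity for all $a$. At $e=1$ the expression equals
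$$\frac{(a-1)^2(a-3)^2(a^2-a+3)}{2a^3-9a+7},$$
which is positive for $a>2$, $a\ne3$.
\end{proof}

\appendix
\section{Proof of Lemma \ref{lem:Lp}}\label{app}

Only projective models need an argument, and we may assume that $\hat B$ is irreducible. We may also use the unnormalised measures $\mu_b=f\sigma_b$, whose masses are bounded below. We must bound $\int f^\ep d\mu_b$. Let $\Sigma\subset\cX$ be the union of the singular loci of the fibres. Up to a bounded factor, $f$ is locally semialgebraic and continuous outside $\Sigma$. So by the \L ojasiewicz inequality it is bounded by a negative power of the distance to $\Sigma$.

We use semistable reduction over a base of any dimension (\cite{ALT}, refining \cite{AK}). It gives a projective alteration $B'\to\hat B$ and a projective modification $\cX'\to\cX_{B'}$, with $B'$ and $\cX'$ smooth. The preimage of $\Sigma$ lies in a simple normal crossing divisor. In local coordinates $z$ adapted to this divisor, the map $\cX'\to B'$ is
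$$t_i=\prod_{k\in I_i}z_k,\qquad 1\le i\le\dim B',$$
with disjoint non-empty sets $I_i$.

By inversion of adjunction, $\cX_{B'}$ is klt and each pair $(\cX_{B'},\{t_i=0\})$ is plt. Let $a_k$ be the log discrepancy of $\{z_k=0\}$ with respect to $(\cX_{B'},\sum_i\{t_i=0\})$. At most one $t_i$ vanishes on this divisor. So $a_k>0$, unless the divisor is the strict transform of some $\{t_i=0\}$, in which case $a_k=0$. Such a strict transform does not map into $\Sigma$. Therefore, for some $N$,
$$\mu_t\wedge\prod_i\Big|\frac{dt_i}{t_i}\Big|^2\le C\prod_k|z_k|^{2a_k}\Big|\frac{dz_k}{z_k}\Big|^2,\qquad f\le C\prod_{a_k>0}|z_k|^{-N}.$$

Each $I_i$ contains at most one index with $a_k=0$. Let $k_i$ be that index if there is one, and any element of $I_i$ otherwise. When all $t_i\ne0$, the remaining $z_k$ are coordinates on the fibre. Choose $\ep$ with $\ep N\le a_k$ for all positive $a_k$. Then the contribution of the chart to $\int f^\ep d\mu_t$ is at most
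$$C\prod_{k\ne k_1,k_2,\dots}\ \int_{|z_k|<1}|z_k|^{a_k}\Big|\frac{dz_k}{z_k}\Big|^2<\infty .$$
Finitely many charts cover the preimage of a compact neighbourhood of $B$. This gives the bound on a dense set of parameters, and Fatou's lemma extends it to all of $B$. \qed

\end{document}
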